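\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}} \newcommand{\bE}{\mathbb{E}} \newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}} \newcommand{\bQ}{\mathbb{Q}} \newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bv}{\mathbf{v}} \newcommand{\bs}{\mathbf{s}}
\newcommand{\bfF}{\mathbf{F}} \newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfQ}{\mathbf{Q}} \newcommand{\bfW}{\mathbf{W}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cE}{\mathcal{E}} \newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}} \newcommand{\cL}{\mathcal{L}} \newcommand{\cM}{\mathcal{M}}
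\newcommand{\cN}{\mathcal{N}} \newcommand{\cO}{\mathcal{O}} \newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}} \newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}} \newcommand{\fX}{\mathfrak{X}}
\newcommand{\sA}{\mathsf{A}} \newcommand{\sB}{\mathsf{B}} \newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}} \newcommand{\sT}{\mathsf{T}} \newcommand{\sw}{\mathsf{w}}
\newcommand{\poly}{\mathrm{poly}} \newcommand{\rel}{\mathrm{rel}}
\newcommand{\up}{\mathrm{up}} \newcommand{\vir}{\mathrm{vir}} \newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Crit}{Crit} \DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{im} \DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\QH}{QH} \DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\rk}{rk}
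\DeclareMathOperator{\Th}{Th} \DeclareMathOperator{\tr}{tr}

\title[Cluster algebra and quivers with potential]{Cluster algebra and quasimap quantum cohomology for quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cluster algebra, quiver with potential, critical cohomology, quasimap}

\begin{document}

\begin{abstract}
For an arbitrary quiver with a nondegenerate convergent potential, we construct a cluster algebra structure on the ring of quasimap quantum multiplications acting on the critical cohomology of the quiver variety.
This removes the acyclicity hypothesis from a theorem of Y.~Zhang and Z.~Zhou, whose statement without a potential fails for an oriented triangle.
When the quiver has a reddening sequence, the structure extends to the upper cluster algebra.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{1ex}

\section{Introduction}

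\subsection{Motivation and background}

The cluster algebras of Fomin and Zelevinsky \cite{FZ-1, BFZ, FZ-4} are commutative rings whose generators are produced from a quiver by repeated mutation.
In physics the same operation is known as Seiberg duality.
Benini--Park--Zhao \cite{BPZ} observed that in a 2d $\cN=(2,2)$ quiver gauge theory, certain generating polynomials of the twisted chiral ring transform under this duality like cluster variables.

To state the prediction geometrically, let $(\bfQ,\bfW)$ be a quiver with potential.
A dimension vector $\bv$ and a stability condition $\theta$ determine a quiver variety $X=\sN/\!\!/_\theta\sG$, and $\bfW$ determines a function $\sw$ on it.

\begin{Conjecture}[Cluster algebra conjecture \cite{BPZ, HZ}; see {\cite[Conj.~1.1]{ZZ}}] \label{Conj}
The cluster algebra $\cA$ of $\bfQ$ embeds in the ring of polynomials in one variable $t$ over the quantum cohomology of the critical locus of $\sw$, with cluster variables going to Chern polynomials of tautological bundles.
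\end{Conjecture}

He--Zhang \cite{HZ} proved this in type $A$.
Zhang--Zhou \cite[Thm.~1.4]{ZZ} replaced Gromov--Witten theory by quasimap theory, and proved the resulting statement for every \emph{oriented-acyclic} quiver.
In that case $\sw=0$ and the critical locus is $X$.
They verify the initial exchange relations by abelianization, and then use the presentation of an acyclic cluster algebra by these relations \cite{BFZ}.

Oriented cycles cause two difficulties.
First, there is no such presentation, and $\cA$ need not even be finitely generated.
Second, the potential can no longer be ignored: we show in \S\ref{Sec-triangle} that the statement for the ambient space $X$ is false for an oriented triangle.
One therefore has to work with the critical locus, which is usually singular.
This paper treats all quivers, dimension vectors and generic stability conditions.

\subsection{Main ideas and results}

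We keep the notation of \cite{ZZ}.
The quiver has no loops or oriented $2$-cycles.
Its gauge nodes are $\bfI=\{1,\dots,n\}$, its frozen nodes are $\bfF=\{n+1,\dots,m\}$, and $\widetilde B$ is the $m\times n$ matrix with entries $b_{ik}=\sharp\{i\to k\}-\sharp\{k\to i\}$.
The flavor torus is $\sT$.
The tautological bundle $V_i$ has rank $\bv_i$ and Chern polynomial $c_t(V_i)=\prod_j(t+\xi^{(i)}_j)$.
We put $V_k^-=\bigoplus_{i\to k}V_i$ and $V_k^+=\bigoplus_{k\to j}V_j$, of ranks $\bv_k^\mp$ respectively.

Quasimap quantum multiplication by tautological classes is given by correspondences that preserve $\sw$.
It therefore acts on the \emph{critical cohomology} $H_\sT(X,\sw)$, the vanishing cycle cohomology of $\sw$ along the central fiber of the affinization map.
These operators and the K\"ahler parameters $(Q^{(k)})^{\pm1}$ generate a commutative unital ring $\QH_\sT^\poly(X,\sw)$; see Def.~\ref{Def-QH}.
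For $\sw=0$ it is the polynomial subring of $\QH_\sT(X)$ considered in \cite[\S2.6]{ZZ}, with $Q$ inverted.
Set
\begin{equation} \label{eqn-R}
R:=\QH_\sT^\poly(X,\sw)\otimes_{\bC[Q^{\pm1}]}\bC[\zeta_1^{\pm1},\dots,\zeta_m^{\pm1}],
\qquad Q^{(k)}=(-1)^{\bv_k^--\bv_k}\prod_{i=1}^m\zeta_i^{-b_{ik}}.
\end{equation}
Since Chern polynomials are monic, there is always a homomorphism
\begin{equation} \label{eqn-psi}
\psi:\bZ[x_1^{\pm1},\dots,x_m^{\pm1}]\to R(\!(t^{-1})\!),\qquad x_i\mapsto\zeta_i\cdot c_t(V_i).
\end{equation}
The question is which Laurent polynomials it sends to polynomials in $t$.
Let $\cA$ be the subring generated by all cluster variables and the frozen variables.

\begin{Theorem}[Thm.~\ref{Thm-emb}] \label{Thm-A}
Let $\bfQ$ be any quiver and $\bfW$ a nondegenerate convergent potential.
For every $\bv$ and every generic $\theta$, the map $\psi$ restricts to a homomorphism
$$
\psi:\cA\to\QH_\sT^\poly(X,\sw)[t]\otimes_{\bC[Q^{\pm1}]}\bC[\zeta^{\pm1}].
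$$
It is injective whenever the $\zeta_i$ are algebraically independent in $R$.
This holds if $H_\sT(X,\sw)\ne0$ and $\widetilde B$ has full rank.
\end{Theorem}

Every quiver has such a potential, and we assume no homogeneity of $\bfW$ and no smoothness of the critical locus.
For oriented-acyclic $\bfQ$ the potential is $0$, and $\psi$ is the map of \cite{ZZ}.
Full rank can always be arranged without changing $(X,\sw)$, by adding frozen nodes of dimension zero.
Thm.~\ref{Thm-emb} also gives a closed formula for the image of every cluster variable.

We do not mutate the geometry.
Instead we attach a quantum relation on $X$ to each suitable module $M$ over the Jacobian algebra.
A presentation of $M$ determines a vector $g\in\bZ^m$ and virtual Euler characteristics $\chi_e^\vir$ of the quiver Grassmannians $\Gr_e(M)$.

\begin{Theorem}[Thm.~\ref{Thm-rel}] \label{Thm-B}
Let $\bfW$ be any convergent potential, possibly degenerate.
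If the presentation of $M$ is isolated (Def.~\ref{Def-isolated}), for example if it is rigid, then
$$
\prod_{i=1}^m c_t(V_i)^{g_i}\sum_e\chi_e^\vir\prod_{k=1}^n
\Big((-1)^{\bv_k^--\bv_k}Q^{(k)}\frac{c_t(V_k^+)}{c_t(V_k^-)}\Big)^{e_k}
\ \in\ \QH_\sT^\poly(X,\sw)[t].
$$
\end{Theorem}

For a simple module this is the exchange relation \cite[Thm.~1.3]{ZZ}.
For the proof we let the quasimap acquire torsion at one point, on condition that the torsion embeds in $M$.
The result is a compact \emph{master space} with a circle action of weight $t$.
An integral over it is a polynomial in $t$, and localization turns it into the sum above.

The same relations show how far $\psi$ can be extended.
Let $\cA^\up$ be the upper cluster algebra, in which the frozen variables are inverted, and let $R[t]_\bfF:=R[t][c_t(V_j)^{-1}:j\in\bfF]$.

\begin{Theorem}[Thm.~\ref{Thm-up}] \label{Thm-C}
Suppose that $\widetilde B$ has full rank, that the gauge subquiver has a reddening sequence, and that $\bfW$ is convergent and restricts to a nondegenerate potential on it.
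Then $\psi(\cA^\up)\subset R[t]_\bfF$.
\end{Theorem}

This is sharp in two ways.
With principal coefficients, no Laurent polynomial outside $\cA^\up$ is sent into $R[t]_\bfF$ for all $\bv$ and $\theta$ (Lemma~\ref{Lemma-converse}).
Without a reddening sequence, the conclusion fails for the Markov quiver (\S\ref{Sec-triangle}).

\begin{Remark}
Several ingredients come from elsewhere.
Quantum multiplication on critical cohomology is studied in \cite{CZ, COZZ}.
The idea that compactness forces a Laurent expression in Chern polynomials to be regular is that of Nekrasov's $qq$-characters \cite{Nek-1}; see \cite{Nek-4, Hao} for vortex versions with more supersymmetry.
The auxiliary node of \S\ref{Sec-pres} is familiar from framed BPS counting \cite{CN}.
Our ambient spaces follow \'Alvarez-C\'onsul--King \cite{ACK}, and the use of a section together with a cosection follows \cite{PV, KL, FK}.
Formulas for cluster variables by virtual counts go back to Nagao \cite{Nag}; see \cite{HK} for analytic potentials.
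\end{Remark}

\begin{Remark}
As in \cite{ZZ}, what we prove is a quasimap version of Conj.~\ref{Conj}.
We do not compare it with stable map invariants, and we do not address the companion conjecture that the rings of mutation-equivalent quivers are isomorphic.
\end{Remark}

\section{Quasimap quantum cohomology with a potential}

\subsection{Quiver varieties and critical cohomology}

Fix vector spaces $V_i$ of dimensions $\bv_i\ge0$.
Let $\sN=\bigoplus_{i\to j}\Hom(V_i,V_j)$ and $\sG=\prod_{k\in\bfI}GL(V_k)$, and let $\sT$ be a maximal torus of $\prod_{j\in\bfF}GL(V_j)$.
We call a representation \emph{unframed} if it is supported on the gauge nodes.
By King's criterion \cite{Kin}, $V\in\sN$ is stable for $\theta\in\bZ^\bfI$ if and only if
\begin{equation} \label{eqn-King}
\theta\cdot\dim V'>0,\qquad\theta\cdot\dim V''<0
\end{equation}
for all nonzero unframed subrepresentations $V'$ and quotients $V''$.
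The group acts freely on the stable locus.
We assume that $\theta$ is generic, meaning that semistable points are stable.
Then $X$ is a smooth open subset of $\fX=[\sN/\sG]$, and it is projective over the affine quotient $X_0$.
We write $p$ for the maps to $X_0$.
Representations over $0\in X_0$ are nilpotent.

A potential $\bfW$ is \emph{convergent} if, for some $C$, the coefficients of its cycles of length $l$ are bounded by $C^l$.
Then $\sw=\tr\bfW$ converges near $0\in\sN$.
Being invariant under change of basis, it converges near every nilpotent representation, and it descends to a neighborhood of $0\in X_0$.
The equation $d\sw=0$ says that all cyclic derivatives $\partial\bfW$ vanish.

Cohomology has complex coefficients, and equivariance refers to maximal compact subgroups when analytic open sets are involved.
Let $D$ run over small invariant open neighborhoods of $0\in X_0$, and put $D_+=D\cap\{\re\sw\ge0\}$.
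Subscripts denote preimages under $p$.

\begin{Definition}
The \emph{critical cohomology} of $X$ is
$$
H_\sT(X,\sw):=\varinjlim_D H^*_\sT(X_D,\,X_D\setminus X_{D_+})=\varinjlim_D H_*^{\mathrm{BM},\sT}(X_{D_+}).
$$
We define $H_\sT(\fX,\sw)$ in the same way. It is a module over $H^*_{\sG\times\sT}(\pt)$.
\end{Definition}

Thus $H_\sT(X,\sw)$ is the cohomology of $p^{-1}(0)$ with coefficients in the vanishing cycle complex.
Working near $p^{-1}(0)$ corresponds to using the completed Jacobian algebra.
For $\sw=0$ we get $H^*_\sT(X)$, since scaling the arrows contracts $X_0$ to the origin.

\begin{Remark} \label{Rk-nonzero}
If $X$ has an isolated $\sT$-fixed point, then $H_\sT(X,\sw)\ne0$.
Indeed, the point is fixed by scaling, so it lies over $0$, and its class restricts to the nonzero Euler class of its tangent space.
This applies to any gauge subquiver with any ranks, if all $\theta_k<0$ and each $k$ has an arrow to a frozen node of its own of dimension at least $\bv_k$.
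One takes each $V_k$ to be a coordinate subspace and all other arrows to be zero.
\end{Remark}

\subsection{Quantum multiplication}

Let $\QM(X,\beta)$ be the space of quasimaps from a parametrized $\bP^1$ \cite{CKM}.
A point is a representation of $\bfQ$ in vector bundles $\cV_i$ with stable general fiber, where $\deg\cV_k=\beta_k$ for $k\in\bfI$ and $\cV_j=V_j\otimes\cO$ for $j\in\bfF$.
We also use its relative versions and the space $Q_{0,3}(X,\beta)\cong\QM(X,\beta)_{\rel\,0,1,\infty}$; see \cite[Rem.~2.7]{ZZ}.
All of them are proper over $X_0$.
The evaluation maps $\ev$ to $X$ and $\widetilde\ev$ to $\fX$ commute with $p$, because $X_0$ is affine.

For a vector space $H$, let $H(\!(Q)\!)$ consist of the series $\sum_{\beta\in\bZ^n}h_\beta Q^\beta$ having finitely many terms with $\theta\cdot\beta\le C$, for each $C$.
Degrees of quasimaps satisfy this condition, and $\theta\cdot\beta>0$ for nonconstant quasimaps.
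For $\alpha\in H_\sT^*(X)$, $\gamma\in H_\sT(X,\sw)$ and $\omega\in H_\sT(\fX,\sw)$, put
\begin{align*}
\alpha*\gamma&:=\sum_\beta Q^\beta\ev_{1*}\big(\ev_2^*\alpha\cdot\ev_3^*\gamma\cap[Q_{0,3}(X,\beta)]_\vir\big),\\
\kappa(\omega)&:=\sum_\beta Q^\beta\ev_{\infty*}\big(\widetilde\ev_0^*\omega\cap[\QM(X,\beta)_{\rel\,\infty}]_\vir\big).
\end{align*}
The cap products are supported over $D_+$, so both series lie in $H_\sT(X,\sw)(\!(Q)\!)$.
The formula for $\kappa$, applied to $\tau\in H^*_{\sG\times\sT}(\pt)$, defines the quantum tautological class $\widehat\tau\in H^*_\sT(X)(\!(Q)\!)$ of \cite{ZZ}.

We need a third operator, which involves no relative points.
Let $\Gamma\subset\fX\times_{X_0}X$ be the closure of the diagonal of $X$, and view $[\Gamma]$ as a cohomology class on $\fX\times X$ supported on $\Gamma$.
Put $\cG=\sum_\beta Q^\beta\cG_\beta$, where
$$
\cG_\beta(\omega):=\pr_{X*}\Big(\widetilde\ev_0^*\omega\cdot(\widetilde\ev_\infty\times\Id)^*[\Gamma]\cap\big([\QM(X,\beta)]_\vir\times[X]\big)\Big)\ \in\ H_\sT(X,\sw).
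$$
The class being pushed forward is supported on $\QM(X,\beta)\times_{X_0}X$, which is proper over $X$.
All these operations extend linearly to series in $Q$.

\begin{Lemma} \label{Lemma-Kirwan}
\begin{enumerate}[label=\arabic*)]
\item The map $\kappa:H_\sT(\fX,\sw)(\!(Q)\!)\to H_\sT(X,\sw)(\!(Q)\!)$ is surjective.
\item $\kappa(\tau\omega)=\widehat\tau*\kappa(\omega)$.
\item $\cG=\cK\circ\kappa$ for an automorphism $\cK$ of $H_\sT(X,\sw)(\!(Q)\!)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1): The constant term of $\kappa$ is restriction to $X$.
Since $\Gamma$ is proper over $\fX$ and meets $X\times X$ in the diagonal, restriction has the section $\gamma\mapsto\pr_{\fX*}(\pr_X^*\gamma\cap[\Gamma])$.
The composite of $\kappa$ with this section is $\Id+O(Q)$, hence invertible.

For 2) and 3) we use the degeneration formula (\cite[\S6.5]{Oko}, \cite[Rem.~2.7]{ZZ}).
It says that when the domain acquires a separating node, the virtual class specializes to $\sum_{\beta_1+\beta_2=\beta}\Delta_X^!$ of the product of the two relative virtual classes.
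This is an identity of cycles in a family of moduli spaces proper over $X_0\times\mathbb{A}^1$.
It may therefore be restricted over $D$, capped with classes supported over $D_+$, and pushed forward.

2): Move the insertion $\tau$ from $0$ to $1$, which does not change its class.
Then degenerate so that $0$ and $1$ lie on two rational tails.
The tails give $\kappa(\omega)$ and $\widehat\tau$, and the central component gives their product.

3): Degenerate so that $0$ and $\infty$ lie on different components.
This gives $\cG=\cK\circ\kappa$, where $\cK$ is defined like $\cG$ with $0$ as a relative point.
Its constant term is the identity, again because $\Gamma$ meets $X\times X$ in the diagonal.
\end{proof}

By 1) and 2), $\tau\mapsto\widehat\tau*(-)$ is a unital ring homomorphism from $H^*_{\sG\times\sT}(\pt)[Q^{\pm1}]$ to the endomorphisms of $H_\sT(X,\sw)(\!(Q)\!)$.

\begin{Definition} \label{Def-QH}
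The \emph{polynomial quasimap quantum cohomology} $\QH_\sT^\poly(X,\sw)$ is the image of this homomorphism.
\end{Definition}

The three parts of the lemma give a test for relations.

\begin{Corollary} \label{Cor-test}
An element $\tau\in H^*_{\sG\times\sT}(\pt)[Q^{\pm1}]$ vanishes in $\QH_\sT^\poly(X,\sw)$ if and only if $\cG(\tau\omega)=0$ for all $\omega\in H_\sT(\fX,\sw)$.
\end{Corollary}

\section{Quantum relations from modules}

In this section $\bfW$ is an arbitrary convergent potential.

\subsection{Presentations and virtual characters} \label{Sec-pres}

Let $J$ be the completed Jacobian algebra and $\fm$ its arrow ideal.
A \emph{module} is a finite-dimensional nilpotent representation of $\bfQ$ with $\partial\bfW=0$.
Paths compose like maps, and $P_i$ is the projective right $J$-module of paths ending at $i$.
A \emph{presentation} of an unframed module $M$ is an exact sequence
\begin{equation} \label{eqn-pres}
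\bigoplus_\mu P_{j_\mu}\xrightarrow{\ f\ }P:=\bigoplus_\lambda P_{i_\lambda}\longrightarrow M^*\longrightarrow0,
\end{equation}
where the sums are finite, $i_\lambda\in\bfI$, and $f_{\lambda\mu}$ is a finite linear combination of paths from $j_\mu$ to $i_\lambda$.
We put $g_i=\sharp\{\mu:j_\mu=i\}-\sharp\{\lambda:i_\lambda=i\}$.

Minimal presentations exist.
Indeed, the kernel $K$ of a projective cover contains $P\fm^N$ for some $N$.
By Nakayama's lemma it is generated by lifts of a basis of $K/K\fm$, and these may be truncated modulo $P\fm^{N+1}$.
For a minimal presentation,
\begin{equation} \label{eqn-g}
g_i=\dim\Ext^1_J(S_i,M)-\dim\Hom(S_i,M),
\end{equation}
where $S_i$ is the simple module.
For a representation $U$, write $f_U:\bigoplus U_{j_\mu}\to\bigoplus U_{i_\lambda}$ for the value of $f$.
If $U$ is a module, tensoring \eqref{eqn-pres} with $U$ and dualizing gives
\begin{equation} \label{eqn-Hom}
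\Hom(U,M)=\Big\{a\in\bigoplus_\lambda U_{i_\lambda}^*\ \Big|\ af_U=0\Big\}.
\end{equation}

Let $\widetilde\bfQ$ be obtained from $\bfQ$ by adding a node $*$ and arrows $a_\lambda:i_\lambda\to*$ and $b_\mu:*\to j_\mu$.
The node $*$ is not gauged. Put
$$
\widetilde\bfW=\bfW+\sum_{\lambda,\mu}a_\lambda f_{\lambda\mu}b_\mu,\qquad\widetilde\sw=\tr\widetilde\bfW.
$$
Consider representations $(U,a,b)$ of $\widetilde\bfQ$ with $\bC$ at $*$, where $U$ is unframed of dimension $e$ and no nonzero subrepresentation of $U$ is killed by $a$.
Their moduli space $\cM_e$ is smooth and quasi-projective.
By \eqref{eqn-Hom}, the Grassmannian $\Gr_e(M)$ of submodules of $M$ is the subset where $U$ is a module, $af_U=0$ and $b=0$.
It consists of critical points of $\widetilde\sw$.

\begin{Definition} \label{Def-isolated}
The presentation is \emph{isolated} if $\Gr_e(M)$ is open in the critical set of $\widetilde\sw$ on $\cM_e$, for every $e$.
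In that case $\chi_e^\vir\in\bZ$ is the Poincar\'e--Hopf index along $\Gr_e(M)$ of the vector field $(d\widetilde\sw)^\dagger$, where $\dagger$ denotes the Hermitian dual.
The \emph{virtual character} is
$$
\cX_f:=x^g\sum_e\chi_e^\vir\,\hat y^e,\qquad\hat y_k:=\prod_{i=1}^mx_i^{-b_{ik}}.
$$
The presentation is \emph{rigid} if $f_M$ is injective.
\end{Definition}

Note that $\chi_0^\vir=1$, and that $\chi_e^\vir=0$ when $\Gr_e(M)$ is empty.

\begin{Lemma} \label{Lemma-isolated}
If $b=0$ at all critical points near $\Gr_e(M)$, for every $e$, then the presentation is isolated.
In particular, rigid presentations are isolated.
\end{Lemma}

\begin{proof}
At a critical point with $b=0$ we have $\partial\bfW=0$ and $af_U=0$.
So we only have to show that $U$ is nilpotent.
Choose $N$ with $P\fm^N\subset\im f$, and let $\pi$ be a path of length $N$ ending at $i_\lambda$.
Modulo longer paths, $a_\lambda\pi$ is a finite linear combination of expressions $(af)_\mu\pi'$ and $a_{\lambda'}\pi'(\partial\bfW)\pi''$.
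The difference is a convergent series in the $a_{\lambda'}\pi'$ with $\pi'$ of length greater than $N$.

At our critical point, the row vector $\mathbf a=(a_\lambda\pi)_{\lambda,\pi}$ therefore satisfies $\mathbf a=\mathbf a\rho_U$.
Here $\rho$ is a fixed matrix of convergent series without constant terms.
The operator $\rho_U$ is nilpotent on $\Gr_e(M)$, so $1-\rho_U$ is invertible nearby, and $\mathbf a=0$.
The subrepresentation of $U$ spanned by the images of the paths of length $N$ is then killed by $a$, so it is zero.

If $f_M$ is injective, then $f_U$ is injective on $\Gr_e(M)$ and hence nearby.
The equation $\partial_a\widetilde\bfW=f_U(b)=0$ then gives $b=0$.
\end{proof}

Write
$$
\cX_f(t):=\sum_e\chi_e^\vir Q^e\,\Upsilon_e,\qquad
\Upsilon_e:=\prod_{i=1}^m c_t(V_i)^{g_i}\prod_{k=1}^n\Big((-1)^{\bv_k^--\bv_k}\frac{c_t(V_k^+)}{c_t(V_k^-)}\Big)^{e_k},
$$
expanded in $t^{-1}$.
By \eqref{eqn-R}, the image of $\cX_f(t)$ in $R(\!(t^{-1})\!)$ is $\psi(\cX_f)$.

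\begin{Theorem} \label{Thm-rel}
For an isolated presentation, the coefficients of all negative powers of $t$ in $\cX_f(t)$ vanish in $\QH_\sT^\poly(X,\sw)$.
In particular, $\psi(\cX_f)\in R[t]$.
\end{Theorem}

The proof occupies the rest of this section. Fix $\beta\in\bZ^n$.

\subsection{The master space}

Let $q=1\in\bP^1$, with ideal sheaf $\fm_q$ and skyscraper sheaf $\cO_q$.
A \emph{$\widetilde\bfQ$-sheaf} of type $(\bv,\beta,\delta)$, where $\delta\in\{0,1\}$, is a representation $\cE$ of $\widetilde\bfQ$ in coherent sheaves on $\bP^1$ with
$$
\rk\cE_k=\bv_k,\quad\deg\cE_k=\beta_k\quad(k\in\bfI),\qquad\cE_j=V_j\otimes\cO\quad(j\in\bfF),\qquad\cE_*=\cO_q^{\oplus\delta}.
$$
It is \emph{stable} if its general fiber is $\theta$-stable and it has no nonzero unframed torsion subobject.
For $\delta=0$ the stable sheaves are the quasimaps.
For $\delta=1$, let $\cT$ be the torsion of a stable sheaf.
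Then $\fm_q\cT$ is unframed, hence zero.
So $\cT=\widetilde U\otimes\cO_q$ for a point $\widetilde U$ of some $\cM_e$.

The \emph{master space} $\cL$ is the set of stable sheaves of type $(\bv,\beta,1)$ such that
\begin{itemize}
\item $b=0$ and $af=0$;
\item the underlying representation of $\bfQ$ is nilpotent and satisfies $\partial\bfW=0$;
\item the general fiber lies over $0\in X_0$.
\end{itemize}
Apply \eqref{eqn-Hom} to the module $\cE/\fm_q\cE$.
It shows that giving $a$ is the same as giving a morphism $\phi:\cE\to M\otimes\cO_q$ of representations of $\bfQ$.
The condition on torsion subobjects says that $\phi$ is injective on the torsion.

\begin{Lemma} \label{Lemma-compact}
The set $\cL$ consists of the members of a flat family over a compact base.
\end{Lemma}

\begin{proof}
Given $(\cE,\phi)$, the sheaf $\cV=\ker\phi$ is a quasimap of degree $\beta-e$, with $0\le e\le\dim M$.
It lies over $0\in X_0$ and satisfies $\partial\bfW=0$.
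Such quasimaps form a compact space.
The natural map $\cE\to\cE(q)$ lands in $\cV(q)$ and has torsion kernel.
Together with $\phi$, it embeds $\cE$ in $\cV(q)\oplus(M\otimes\cO_q)$, as the preimage of a subrepresentation of dimension $e$ of $\cV(q)/\cV\oplus M$.
Conversely, the preimage of any such subrepresentation belongs to $\cL$.
So we may take as base a finite union of relative quiver Grassmannians over compact spaces.
\end{proof}

\subsection{Smooth ambient spaces}

Let $z_0,z_\infty\in H^0(\cO(1))$ vanish at $0,\infty$ and agree at $q$.
For $r\gg0$ put $\sA_i=H^0(\cE_i(r-1))$ and $\sB_i=H^0(\cE_i(r))$.
The two maps $z_0,z_\infty:\sA_i\to\sB_i$ recover $\cE_i$ through the resolution
\begin{equation} \label{eqn-Beilinson}
0\to\sA_i\otimes\cO(-r-1)\to\sB_i\otimes\cO(-r)\to\cE_i\to0.
\end{equation}
The first map has fibers $z_0$, $z_\infty$, $z_0-z_\infty$ at $0,\infty,q$, up to scalars.
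Moreover, $R\Hom(\cE_i,\cE_j)$ is computed, also in families, by
\begin{equation} \label{eqn-RHom}
\Hom(\sA_i,\sA_j)\oplus\Hom(\sB_i,\sB_j)\to\Hom(\sA_i,\sB_j)^{\oplus2}.
\end{equation}

Consider all tuples $(\Phi_\sA,\Phi_\sB,z_0,z_\infty)$, where $\Phi_\sA$ and $\Phi_\sB$ are representations of $\widetilde\bfQ$ on $\sA$ and $\sB$.
The maps $z_0,z_\infty$ are arbitrary at the gauge nodes and are the standard ones elsewhere.
These tuples are representations of a quiver whose gauge nodes are two copies of $\bfI$.
A $\widetilde\bfQ$-sheaf gives a zero of
$$
s=(s_0,s_\infty),\qquad s_c=\Phi_\sB z_c-z_c\Phi_\sA.
$$
For an integer $L$, put $\Theta(\cE)=\sum_{k\in\bfI}(L\theta_k\rk\cE_k-\deg\cE_k)$ and
$$
\Theta(\sA,\sB)=\Theta(\sB\otimes\cO(-r))-\Theta(\sA\otimes\cO(-r-1)).
$$
This is a stability condition for tuples, in the sense of \eqref{eqn-King}.

\begin{Lemma} \label{Lemma-GIT}
Given a bounded family of stable $\widetilde\bfQ$-sheaves, take $L$ large and then $r$ large.
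Then all the associated tuples are $\Theta$-stable.
\end{Lemma}

\begin{proof}
Choose $C$ such that subsheaves of $\bigoplus_k\cE_k$ have degree at most $C$ and quotients have degree at least $-C$.
Take $L>C$.
A nonzero unframed subobject of $\cE$ has positive rank, so it has $\Theta\ge L-C>0$.
A nonzero unframed quotient has $\Theta<0$, whether or not it is torsion.
Take $r>L\max|\theta_k|$.
Then nonzero subsheaves of sums of copies of $\cO(-r-1)$ have $\Theta>0$.

Let $(\sA',\sB')$ be a nonzero unframed subrepresentation of the tuple.
It defines a nonzero sheaf $\cE'$ by \eqref{eqn-Beilinson}, with a map to $\cE$.
The image is an unframed subobject.
By the snake lemma, the kernel lies in $(\sA/\sA')\otimes\cO(-r-1)$.
Hence $\Theta(\sA',\sB')=\Theta(\cE')>0$.

For a nonzero unframed quotient, the map $\sA''\otimes\cO(-r-1)\to\sB''\otimes\cO(-r)$ is not an isomorphism, and its cokernel is an unframed quotient of $\cE$.
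Hence $\Theta(\sA'',\sB'')=\Theta(\mathrm{coker})-\Theta(\ker)<0$.
\end{proof}

The moduli space of $\Theta$-stable tuples is a smooth quasi-projective variety, and $s$ is a section of a vector bundle $\bE$ on it.
Restrict to the open set where $z_0,z_\infty$ are injective and $\sB=z_0\sA+z_\infty\sA$.
There the zeros of $s$ are $\widetilde\bfQ$-sheaves.
They have no nonzero unframed torsion subobject, since it would have $\Theta<0$.
Remove the closed set of zeros whose general fiber is not stable, and call the result $Y(\bv,\beta,\delta)$.
We use
$$
Y=Y(\bv,\beta,1),\qquad Y'_e=Y(\bv,\beta-e,0),\qquad Y''_e=Y(0,e,1),\qquad0\le e\le\dim M.
$$
Choose $L$ and $r$ once, so that these contain $\cL$, $\QM(X,\beta-e)$ and $\Gr_e(M)$ respectively.
By Lemma~\ref{Lemma-compact}, $\cL\subset Y$ is compact.
The zero scheme of $s$ in $Y'_e$ is $\QM(X,\beta-e)$, and by \eqref{eqn-RHom} the localized Euler class of $(\bE,s)$ is its virtual class.

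A circle $S^1$ acts on $Y$ by scaling $\sA_*=\sB_*=\bC$, and it commutes with $\sT$.
Fix invariant Hermitian metrics at the nodes that are not gauged.
A stable tuple then has unique metrics at the gauge nodes solving the moment map equation \cite{Kin}.
The resulting metrics on the tautological bundles are smooth, invariant, and compatible with direct sums.

\subsection{A cosection and integration}

For $c\in\{0,\infty\}$ let $z_c^+=(z_c^\dagger z_c)^{-1}z_c^\dagger$, a left inverse of $z_c$, and put $\Phi^c=\Phi_\sB-s_cz_c^+$.
Then $\Phi^cz_c=z_c\Phi_\sA$.
So $\Phi^c$ induces a representation on $\sB/z_c\sA$, which is $V_j$ at a frozen node $j$ and zero at $*$.
This defines a smooth, not necessarily holomorphic, map $\ev_c:Y\to\fX$.
It is $\sT$-equivariant and $S^1$-invariant, and it extends evaluation of sheaves at $c$.

Near the zeros of $s$ at which $\Phi_\sB$ is nilpotent, define a smooth section $\sigma$ of $\bE^*$ by
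$$
\sigma(\eta_0,\eta_\infty)=\int_0^1d\widetilde\sw_{(1-\epsilon)\Phi^\infty+\epsilon\Phi^0}\big(\eta_\infty z_\infty^+-\eta_0z_0^+\big)\,d\epsilon.
$$
Traces are additive, so $\widetilde\sw(\Phi^c)=\widetilde\sw(\Phi_\sA)+\sw\circ\ev_c$. Therefore
\begin{equation} \label{eqn-sigma}
\sigma(s)=\widetilde\sw(\Phi^0)-\widetilde\sw(\Phi^\infty)=\sw\circ\ev_0-\sw\circ\ev_\infty.
\end{equation}
At a zero of $s$, the equation $\sigma=0$ reads $z_c^+\,\partial\widetilde\bfW(\Phi_\sB)=0$ for both $c$.
Composing with $z_c$ gives $\partial\widetilde\bfW(\Phi_\sA)=0$, and hence $\partial\widetilde\bfW(\Phi_\sB)=0$, because $\sB=z_0\sA+z_\infty\sA$.
So $\sigma$ vanishes at a zero of $s$ exactly when the sheaf satisfies $\partial\widetilde\bfW=0$.
Put
$$
\Crit(Y)=\{s=0,\ \sigma=0,\ p\circ\ev_\infty=0\}.
$$
The same definitions apply to $Y'_e$ and $Y''_e$.

\begin{Lemma} \label{Lemma-open}
The master space $\cL$ is an open subset of $\Crit(Y)$.
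\end{Lemma}

\begin{proof}
It is clearly a subset.
Let $y_l\in\Crit(Y)$ converge to $y\in\cL$.
The torsion of $y_l$ is given by the subrepresentation $\widetilde U_l=\ker(z_0-z_\infty)$ of $\sA$, which is a critical point of some $\cM_e$.
Along a subsequence, $e$ is constant and the subspaces $\widetilde U_l$ converge to a subrepresentation of the torsion of $y$ containing $\sA_*$.
This limit lies in $\Gr_e(M)$.
Since the presentation is isolated, $\widetilde U_l\in\Gr_e(M)$ for large $l$.

The map $b$ factors through the torsion, so it vanishes for $y_l$.
The torsion of $y_l$ is nilpotent, and so is the quotient by it, which is a quasimap over $0\in X_0$.
Hence $y_l$ is nilpotent, and $\partial\widetilde\bfW=0$ gives $y_l\in\cL$.
\end{proof}

Let $C$ be a compact invariant open subset of $\Crit(Y)$ consisting of nilpotent sheaves.
Let $\omega\in H_\sT(\fX,\sw)$ be defined over $D$.
Choose a relatively compact invariant neighborhood $Y^\circ$ of $C$.
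We take it so small that its closure lies in the domain of $\sigma$, is mapped into $D$ by both maps $p\circ\ev_c$, and meets $\Crit(Y)$ only in $C$.
On $Y^\circ\times X$ consider the equivariant class
\begin{equation} \label{eqn-Omega}
\Omega=(s+\sigma^\dagger)^*\Th(\bE)\cdot\ev_0^*\omega\cdot(\ev_\infty\times\Id)^*[\Gamma],
\end{equation}
where $\Th$ is the Thom class.
It is supported on the set of $(y,x)$ with
$$
s(y)=-\sigma^\dagger(y),\qquad\re\sw(\ev_0y)\ge0,\qquad p(\ev_\infty y)=p(x).
$$
By \eqref{eqn-sigma}, these conditions imply
\begin{equation} \label{eqn-positive}
\re\sw(x)=\re\sw(\ev_0y)+|\sigma(y)|^2\ \ge\ 0.
\end{equation}
If $p(x)=0$, the left side is zero.
Then $\sigma(y)=s(y)=0$, so $y\in C$.

The same conditions define a compact subset of $\overline{Y^\circ}\times X$, and we have just seen that its part over $\partial Y^\circ$ avoids $p^{-1}(0)$.
So for small $D'$, the support of $\Omega$ over $X_{D'}$ lies in the product of a compact subset of $Y^\circ$ with $X_{D'_+}$.
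Integration over $Y^\circ$ therefore gives a class
\begin{equation} \label{eqn-int}
\int_C\omega\ \in\ H_{\sT\times S^1}(X,\sw)=H_\sT(X,\sw)[t].
\end{equation}
By excision it does not depend on $Y^\circ$.
We normalize $t$ so that $\sA_*$ has weight $-t$.

The construction also applies to $Y'_e$, with no circle.
There $\Crit(Y'_e)$ is a closed subset of the compact set of quasimaps over $0\in X_0$.

\begin{Lemma} \label{Lemma-factors}
\begin{enumerate}[label=\arabic*)]
\item $\int_{\Crit(Y'_e)}\omega=\cG_{\beta-e}(\omega)$.
\item On $Y''_e$ the rank of $\bE$ equals the dimension. The set $\Gr_e(M)$ is open in the zero set of $s+\sigma^\dagger$, and the index along it is $\chi_e^\vir$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1): Let $Y^\circ$ be a small neighborhood of the set of all quasimaps over $0$.
Replace $s+\sigma^\dagger$ in \eqref{eqn-Omega} by $s+\epsilon\sigma^\dagger$, with $0\le\epsilon\le1$.
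Then \eqref{eqn-positive} holds with $\epsilon|\sigma|^2$ in place of $|\sigma|^2$, and $p(x)=0$ still forces $s=0$.
So the support condition holds uniformly in $\epsilon$, and the integral is independent of $\epsilon$.
At $\epsilon=0$ the Thom class gives the virtual class, and we obtain $\cG_{\beta-e}(\omega)$.

2): Identify $\sA$ with $\sB$ by $z_\infty$, and put $\Phi=\Phi_\sB$, $Z=z_0-1$ and $\Psi=\Phi_\sB-\Phi_\sA$.
Near $\Gr_e(M)$, this identifies $Y''_e$ with the total space of a vector bundle over $\cM_e$, with base point $\Phi$ and fiber coordinate $\nu=(Z,\Psi)$.
We have
$$
s=([\Phi,Z]+\Psi+Z\Psi,\ \Psi).
$$
The linear part in $\nu$ is injective, since $\Phi$ has trivial stabilizer.
The map $(\eta_0,\eta_\infty)\mapsto\eta_\infty-\eta_0$ identifies its cokernel with $T\cM_e$, and at $\nu=0$ it identifies $\sigma$ with $d\widetilde\sw$.

Here $\sigma(s)=0$ by \eqref{eqn-sigma}.
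So for every $\epsilon>0$ the zero set of $s+\epsilon\sigma^\dagger$ is $\{s=\sigma=0\}$, which is locally $\Gr_e(M)$.
Split $\bE$ orthogonally into the image of the linear part and $T\cM_e$. Then
$$
s+\epsilon\sigma^\dagger=(\nu,\ \epsilon\,(d\widetilde\sw)^\dagger)+O(|\nu|^2+\epsilon|\nu|).
$$
For small $\epsilon$ and $\nu$, scaling the error term to zero creates no new zeros.
The index is thus that of $(d\widetilde\sw)^\dagger$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Thm.~\ref{Thm-rel}]
By Lemma~\ref{Lemma-open} the integral $\int_\cL\omega$ is defined, and it is a polynomial in $t$.
The class $\Omega$ has compact support along the manifold $Y^\circ$, and $S^1$ acts trivially on $X$.
So we may compute the integral by the Atiyah--Bott formula for $S^1$.

A fixed tuple is the sum of its weight spaces.
By stability it has no unframed summand, so only the weight $0$ of the frozen nodes and the weight $-t$ of $*$ occur.
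For a fixed point of $\cL$ the second summand has rank zero, because the general fiber is stable.
Thus near $\cL$ the fixed locus is $\bigsqcup_eY'_e\times Y''_e$, and
$$
\cL^{S^1}=\bigsqcup_e\Crit(Y'_e)\times\Gr_e(M).
$$
On each product, $s+\sigma^\dagger$ is the direct sum of the sections of the two factors, and the maps $\ev_c$ factor through $Y'_e$.

By Lemma~\ref{Lemma-factors} 2), the second factor contributes a compactly supported class of top degree, with integral $\chi_e^\vir$.
We therefore need the moving part of $TY-\bE$ only on $Y'_e\times\{\pt\}$.
Write $\chi(i,j)$ for the class of the complex \eqref{eqn-RHom}. Then
$$
TY-\bE=\sum_{(i\to j)\in\widetilde\bfQ}\chi(i,j)-\sum_{k\in\bfI}\chi(k,k).
$$
On $Y'_e$ we have $\sB_i-\sA_i=\ev_0^*V_i$.
At a point of $Y''_e$ we have $\sA_i=\sB_i=\bC_{-t}^{\oplus e_i}$.
Here we set $e_*=1$, $V_*=0$, and $e_j=0$ for $j\in\bfF$.
The moving part of $\chi(i,j)$ is therefore
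$$
e_j\Hom(V_i,\bC_{-t})-e_i\Hom(\bC_{-t},V_j).
$$
The bundles $\Hom(V_i,\bC_{-t})$ and $\Hom(\bC_{-t},V_i)$ have Euler classes $(-1)^{\bv_i}c_t(V_i)$ and $c_t(V_i)$.
So the inverse Euler class of the moving part of $TY-\bE$ is
$$
\prod_k\Big(\frac{(-1)^{\bv_k^-}c_t(V_k^+)}{c_t(V_k^-)}\Big)^{e_k}\cdot\prod_k(-1)^{\bv_ke_k}\cdot
\frac{\prod_\mu c_t(V_{j_\mu})}{\prod_\lambda(-1)^{\bv_{i_\lambda}}c_t(V_{i_\lambda})}=\pm\Upsilon_e.
$$
The three factors come from the arrows of $\bfQ$, the gauge nodes, and the arrows at $*$.
The sign is independent of $e$ and $\beta$.
With Lemma~\ref{Lemma-factors} 1) we obtain
$$
\sum_e\chi_e^\vir\,\cG_{\beta-e}(\Upsilon_e\,\omega)=\pm\int_\cL\omega\ \in\ H_\sT(X,\sw)[t].
$$
The left side is the coefficient of $Q^\beta$ in $\cG(\cX_f(t)\,\omega)$.
Since $\beta$ was arbitrary, $\cG(\cX_f(t)\,\omega)$ contains no negative power of $t$, for any $\omega$.
Now apply Cor.~\ref{Cor-test}.
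\end{proof}

\section{Cluster algebras and quasimap $\QH$}

\subsection{Laurent property of virtual characters}

Mutation at $k\in\bfI$ replaces $x_k$ by
\begin{equation} \label{eqn-exchange}
x_k'=x_k^{-1}(1+\hat y_k)\prod_{i:\,b_{ik}>0}x_i^{b_{ik}}.
\end{equation}
The upper cluster algebra $\cA^\up$ consists of the elements that are Laurent polynomials in the $m$ variables of every seed.
If $\widetilde B$ has full rank, it suffices to check the initial seed and its $n$ neighbors \cite[Cor.~1.9]{BFZ}.

Let $\bfQ^\bullet$ be obtained from $\bfQ$ by adding \emph{principal coefficients}, that is, a frozen node $k^\bullet$ and an arrow $k\to k^\bullet$ for each $k\in\bfI$.
Its matrix has full rank.
We give it the potential $\bfW$.
The new nodes are sinks, so a presentation for $\bfQ$ is also one for $\bfQ^\bullet$, with the same $\cM_e$, $\widetilde\sw$ and $\chi_e^\vir$.

\begin{Lemma} \label{Lemma-converse}
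Consider the quiver $\bfQ^\bullet$.
If a Laurent polynomial $\varphi$ satisfies $\psi(\varphi)\in R[t]_\bfF$ for all $\bv$ and $\theta$, then $\varphi\in\cA^\up$.
\end{Lemma}

\begin{proof}
Fix $k\in\bfI$.
Let $\bv$ be $1$ at $k$ and $k^\bullet$ and $0$ elsewhere, and let $\theta_k<0$.
Then $X$ is a point and $\sw=0$.
If $\xi$ and $u$ are the Chern roots at $k$ and $k^\bullet$, the only relation is $u-\xi=(Q^{(k)})^{-1}$ \cite[Thm.~1.2]{ZZ}.
So $R=\bC[u,\zeta^{\pm1}]$.
Put $\eta=\psi(\hat y_k)=-Q^{(k)}(t+u)$. Then $R[t]_\bfF=R[\eta^{\pm1}]$, and
$$
\psi(x_k)=-\zeta_k(Q^{(k)})^{-1}(1+\eta),\qquad\psi(x_i)=\zeta_i\quad(i\ne k,k^\bullet).
$$
Write $\varphi=\sum_dx_k^d\varphi_d$, where $\varphi_d$ is a Laurent polynomial in $\hat y_k$ and the $x_i$ with $i\ne k,k^\bullet$.
The monomial $Q^{(k)}$ does not involve $\zeta_k$.
Comparing powers of $\zeta_k$, we see that each $(1+\hat y_k)^d\varphi_d$ is a Laurent polynomial.
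By \eqref{eqn-exchange}, $\varphi$ is a Laurent polynomial in the seed mutated at $k$.
\end{proof}

\begin{Lemma} \label{Lemma-character}
Suppose that $\widetilde B$ has full rank and that $f$ is an isolated presentation of $M$.
Then $\cX_f\in\cA^\up$, and its Newton polytope lies in that of $x^g\sum_e\chi(\Gr_e(M))\,\hat y^e$.
\end{Lemma}

\begin{proof}
For the first claim, apply Thm.~\ref{Thm-rel} and Lemma~\ref{Lemma-converse} to $\bfQ^\bullet$, and then set all $x_{k^\bullet}=1$.

For the second we use a standard observation (see \cite{Fei}).
Let $e$ be a vertex of the convex hull of the dimension vectors of submodules of $M$.
If $U,U'\in\Gr_e(M)$, then $\dim(U\cap U')+\dim(U+U')=2e$ forces $U=U'$.
So $\chi(\Gr_e(M))=1$ at every vertex, while $\chi_e^\vir=0$ outside the convex hull.
\end{proof}

\begin{Lemma} \label{Lemma-Newton}
Suppose that $\widetilde B$ has full rank, and let $\varphi,\varphi'\in\cA^\up$ be nonzero.
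If the Newton polytope of $\varphi$ lies in that of $\varphi'$ in one seed, then it does so in every seed.
\end{Lemma}

\begin{proof}
Consider real valuations $v$ of $\bQ(x_1,\dots,x_m)$ that are trivial on $\bQ$.
Call $v$ generic for a seed if its values on the variables of that seed are linearly independent over $\bQ$.
Any independent values can be prescribed.
The value of $v$ on a Laurent polynomial is then the minimum of the corresponding linear form on its Newton polytope.
So the inclusion of polytopes is equivalent to $v(\varphi)\ge v(\varphi')$ for all generic $v$.

Full rank is preserved by mutation, so the two monomials of an exchange relation are distinct.
Hence, for generic $v$, the sum $v(x_k')+v(x_k)$ is an integer combination of the other $v(x_i)$.
It follows that all seeds have the same generic valuations.
\end{proof}

\subsection{From cluster to $\QH_\sT$}

A potential is \emph{nondegenerate} if no sequence of mutations of $(\bfQ,\bfW)$, at any nodes, creates a $2$-cycle.
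By \cite[Cor.~7.4]{DWZ-1}, this is guaranteed by the nonvanishing of countably many nonzero polynomials in the coefficients.
The coefficients can therefore be chosen in the unit disc, so convergent nondegenerate potentials exist.

We use the following result of Derksen--Weyman--Zelevinsky \cite[Thms.~5.1 and 7.1]{DWZ-2}.
For nondegenerate $\bfW$, every non-initial cluster variable is of the form
\begin{equation} \label{eqn-DWZ}
x^g\sum_e\chi(\Gr_e(M))\,\hat y^e,\qquad\text{with}\quad\dim\Hom(M,M)+g\cdot\dim M=0.
\end{equation}
Here $M$ is a module, the sum is the $F$-polynomial, and the $\mathbf g$-vector $g$ is given by \eqref{eqn-g}.
(Their exchange matrix is the negative of ours, which accounts for the sign in our $\hat y_k$.)
As we mutate only at gauge nodes, the $F$-polynomial involves only these nodes, so $M$ is unframed.
By \cite[Cor.~6.3]{FZ-4}, the same formula, with the $\hat y_k$ of $\bfQ^\bullet$, gives the corresponding cluster variable of $\bfQ^\bullet$.

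Write $[\,\cdot\,]_+$ for the polynomial part of a series in $t^{-1}$.

\begin{Theorem} \label{Thm-emb}
Let $\bfW$ be a nondegenerate convergent potential on $\bfQ$.
For every $\bv$ and every generic $\theta$, the following hold.
\begin{enumerate}[label=\arabic*)]
\item $\psi(\cA)\subset R[t]$. The cluster variable \eqref{eqn-DWZ} is sent to
$$
\sum_e\chi(\Gr_e(M))\cdot\zeta^{g-\widetilde Be}\cdot\Big[\prod_{i=1}^mc_t(V_i)^{(g-\widetilde Be)_i}\Big]_+.
$$
\item $\psi$ is injective if $\bC[\zeta^{\pm1}]\to R$ is injective. This holds if $H_\sT(X,\sw)\ne0$ and $\widetilde B$ has full rank.
\item Both statements also hold for $(\bfQ^\bullet,\bfW)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
1): Take $M$ as in \eqref{eqn-DWZ}, and let $f$ be a minimal presentation.
By \eqref{eqn-Hom},
$$
\dim\ker f_M=\dim\Hom(M,M)+g\cdot\dim M=0.
$$
So $f$ is rigid, hence isolated by Lemma~\ref{Lemma-isolated}.

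Work first with $\bfQ^\bullet$, and let $\varphi$ be the cluster variable given by $M$.
By Lemmas~\ref{Lemma-character} and \ref{Lemma-Newton}, the Newton polytope of $\cX_f$ lies in that of $\varphi$ in every seed.
In a seed containing $\varphi$ the latter is a point, so $\cX_f$ is a constant multiple of $\varphi$.
The constant is $\chi_0^\vir=1$. Therefore
$$
\chi_e^\vir=\chi(\Gr_e(M))\qquad\text{for all }e.
$$
Thus every non-initial cluster variable of $\bfQ$ or $\bfQ^\bullet$ is a virtual character.
By Thm.~\ref{Thm-rel} its image is a polynomial, and so equals its own polynomial part.

2): For a nonzero Laurent polynomial $\sum_dc_dx^d$, the leading coefficient in $t$ of its image is $\sum c_d\zeta^d$, summed over the exponents that maximize $d\cdot\bv$.
It is nonzero if $\bC[\zeta^{\pm1}]$ embeds in $R$.
If $H_\sT(X,\sw)\ne0$, then $\bC[Q^{\pm1}]$ acts faithfully on $H_\sT(X,\sw)(\!(Q)\!)$, so it embeds in $\QH_\sT^\poly(X,\sw)$.
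If $\widetilde B$ has full rank, then $\bC[\zeta^{\pm1}]$ is free over $\bC[Q^{\pm1}]$, and base change preserves this embedding.

3): The arguments above cover $\bfQ^\bullet$ as well.
\end{proof}

For $M=S_k$, the formula in 1) is the expression for $\psi(x_k')$ by truncated Chern quotients in \cite[Thm.~1.4]{ZZ}.
Giving the nodes $k^\bullet$ dimension zero does not change $(X,\sw)$.
So by 3), the cluster algebra with principal coefficients embeds whenever the critical cohomology is nonzero.

\subsection{Upper cluster algebras}

\begin{Theorem} \label{Thm-up}
Suppose that $\widetilde B$ has full rank and that the full subquiver $\bfQ_\bfI$ on the gauge nodes has a reddening sequence.
Let $\bfW$ be a convergent potential whose restriction to $\bfQ_\bfI$ is nondegenerate.
Then $\psi(\cA^\up)\subset R[t]_\bfF$ for every $\bv$ and every generic $\theta$.
\end{Theorem}

An element of $\cA^\up$ is \emph{pointed at} $g\in\bZ^m$ if in every seed $\bs$ it equals $x_\bs^{g_\bs}F_\bs(\hat y_\bs)$.
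Here $F_\bs$ is a polynomial with constant term $1$, and $g_\bs$ is obtained from $g$ by tropical mutation.
Under our hypotheses the following facts are known.
\begin{enumerate}[label=(\alph*)]
\item The Jacobian algebra $J_\bfI$ of $\bfQ_\bfI$ is finite-dimensional \cite[Rem.~1.2.7]{Qin}.
\item Any choice of one element pointed at each $g\in\bZ^m$ is a $\bZ$-basis of $\cA^\up$ \cite[Thm.~1.2.1]{Qin}.
\item Let each $k\in\bfI$ occur $\max(-g_k,0)$ times among the $i_\lambda$ and $\max(g_k,0)$ times among the $j_\mu$.
Let $M^*$ be the cokernel of a general map $f$ between the corresponding projective $J_\bfI$-modules.
Then the generic character $\bL_g=x^g\sum_e\chi(\Gr_e(M))\,\hat y^e$ is pointed at $g$ (\cite[Thm.~1.3]{Pla}; see \cite[Thm.~1.2.3]{Qin} and \cite{GLS}).
\end{enumerate}

\begin{proof}[Proof of Thm.~\ref{Thm-up}]
Fix $g$, and choose $l$ with $\fm^l=0$ in $J_\bfI$.
Let $f$ range over the matrices as in (c) whose entries are combinations of paths in $\bfQ_\bfI$ of length less than $l$.
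To obtain a presentation over $J$, add as further relations all paths of length at most $l$ from frozen nodes to the $i_\lambda$.
These suffice by Nakayama's lemma, and they do not affect $\cM_e$ or $\widetilde\sw$.

\emph{Step 1: for almost every $f$ the presentation is isolated.}
The space $\cM_e$ is a vector bundle over $\cN_e=\{b=0\}$.
On it $\widetilde\sw=\sw+\langle\varsigma_f,b\rangle$, where $\varsigma_f=af_U$ is a section of the dual bundle.
At points where $U$ is a module, the functionals $a_\lambda\pi$ with $\pi$ of length less than $l$ span $U^*$.
So the sections $\varsigma_f$ generate the dual bundle near these points.
In such a neighborhood, stratify $\{\sw=0\}$ so that Thom's condition holds \cite{Hir}.
This means that a limit of the lines spanned by $d\sw$ annihilates the tangent space of the stratum at the limit point.
By Sard's theorem, for almost every $f$ the restriction of $\varsigma_f$ to each stratum is transverse to zero, for all $e$.

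Suppose that critical points $(y_h,b_h)$ with $b_h\ne0$ converge to $(y,0)\in\Gr_e(M)$.
The derivative $d\varsigma_f$ is surjective at $y$, hence at $y_h$ for large $h$.
So $d\sw(y_h)=-\langle d\varsigma_f(y_h),b_h\rangle$ is nonzero.
Along a subsequence, the lines spanned by these covectors converge to the line of $\langle d\varsigma_f(y),b\rangle$, for some $b\ne0$.
This covector annihilates the tangent space of the stratum of $y$, which contradicts transversality.
Now apply Lemma~\ref{Lemma-isolated}.

Choose $f$ satisfying both Step 1 and (c), and put $\bL_g^\vir=x^g\sum_e\chi_e^\vir\hat y^e$.
It differs from $\cX_f$ by a Laurent monomial in the frozen variables, so $\psi(\bL_g^\vir)\in R[t]_\bfF$ by Thm.~\ref{Thm-rel}.
By (b), the following step completes the proof.

\emph{Step 2: $\bL_g^\vir$ is pointed at $g$.}
By Lemmas~\ref{Lemma-character} and \ref{Lemma-Newton}, it lies in $\cA^\up$, and its Newton polytope lies in that of $\bL_g$ in every seed.
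Also $\bL_g^\vir/\bL_g$ lies in the field $\bQ(\hat y)$, which is the same for all seeds.
So $\bL_g^\vir=x_\bs^{g_\bs}F_\bs(\hat y_\bs)$ for polynomials $F_\bs$.
We must show that $F_\bs(0)$ is independent of $\bs$, since it is $1$ for the initial seed.

Let $\bs'=\mu_k(\bs)$.
Exchanging the two seeds if necessary, assume that $d:=(g_\bs)_k\ge0$.
Put $\eta=\hat y_{k;\bs'}=\hat y_{k;\bs}^{-1}$.
The tropical mutation rule says that $x_\bs^{g_\bs}=x_{\bs'}^{g_{\bs'}}(1+\eta)^d$.
Each other $\hat y_i$ is multiplied by a rational function of $\eta$.
Setting these to zero in $F_\bs$ and $F_{\bs'}$, we get polynomials $h,h'$ in one variable with $(1+\eta)^dh(\eta^{-1})=h'(\eta)$.
Hence $h$ is constant and $h'(0)=h(0)$.
\end{proof}

\section{Examples}

\subsection{A two-step flag variety}

Take the triangle $3\to1\to2\to3$ with node $3$ frozen.
Let $\bv=(1,1,N)$ with $N\ge3$, let $\theta=(1,-1)$, and let $\bfW$ be the cycle.
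Then $X$ is the total space of $\cO(-1,-1)$ over $\bP^{N-1}\times\bP^{N-1}$, and the critical locus is the flag variety $\mathrm{Fl}(1,N-1;N)$.
Apply Thm.~\ref{Thm-emb} to the cluster variable $(x_1+x_2+x_3)/(x_1x_2)$.
It says that $(t+\xi_1)(t+\xi_2)$ divides
$$
\prod_{j=1}^N(t+u_j)+(Q^{(2)})^{-1}(t+\xi_1)+(-1)^{N-1}Q^{(1)}(t+\xi_2),
$$
where $\xi_1,\xi_2$ and $u_j$ are the Chern roots.
This is a quantum Whitney relation for the flag variety.
The initial exchange relations only give divisibility by each factor separately.

\subsection{Two counterexamples} \label{Sec-triangle}

Take the oriented triangle $1\to2\to3\to1$ of gauge nodes, with each arrow repeated $r$ times.
Add one frozen node $0$ and one arrow $0\to1$.
The matrix $\widetilde B$ has full rank.
Let all $\bv_i=1$ and all $\theta_k=1$.
Then $X$ is the total space of $\cO(-1,-1)^{\oplus r}$ over $\bP^{r-1}\times\bP^{r-1}$, and $\sT$ acts trivially on it.
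Put
$$
\alpha_1=\xi_2-\xi_1,\qquad\alpha_2=\xi_3-\xi_2,\qquad\alpha_3=\xi_1-\xi_3.
$$
The relations \cite[Thm.~1.2]{ZZ} for the effective degrees $(0,0,1)$, $(0,1,1)$, $(1,1,1)$ are
$$
\alpha_2^r=Q^{(3)}\alpha_3^r,\qquad\alpha_1^r=Q^{(2)}Q^{(3)}\alpha_3^r,\qquad\xi_1-u=Q^{(1)}Q^{(2)}Q^{(3)}.
$$
Suppose that $H_\sT(X,\sw)\ne0$. It is free of finite rank over $\bC[u]$.
Since $\alpha_1+\alpha_2+\alpha_3=0$ and the $Q^{(k)}$ are independent, the only joint eigenvalue of the $\alpha_i$ is zero.
So they are nilpotent, and the reduced quotient of $R$ is $\bC[u,\zeta^{\pm1}]$.
In this quotient
$$
\xi_1=\xi_2=\xi_3=\xi:=u+(-1)^r\zeta_0^{-1}.
$$

\emph{The potential is necessary in Thm.~\ref{Thm-emb}.}
Let $r=1$ and $\bfW=0$, so that $X=\mathbb{A}^1$.
Mutating at $2$ and then at $3$ gives the cluster variable $(x_1+x_2+x_3)/(x_2x_3)$.
Its image is
$$
\frac{\zeta_1+\zeta_2+\zeta_3}{\zeta_2\zeta_3}\cdot\frac1{t+\xi}.
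$$
This is not a polynomial, even after inverting $t+u$.
So \cite[Thm.~1.4]{ZZ} becomes false if its acyclicity hypothesis is simply deleted.

\emph{The reddening sequence cannot be omitted in Thm.~\ref{Thm-up}.}
Let $r=2$, so that $\bfQ_\bfI$ is the Markov quiver.
Let $\bfW$ be the sum of two triangles with no common arrow, which is nondegenerate on $\bfQ_\bfI$ \cite[Example~8.6]{DWZ-1}.
Then $\sw$ has two critical points on $X$, both nondegenerate and both in the zero section, so $H_\sT(X,\sw)\ne0$.
The exchange polynomials are $x_0x_3^2+x_2^2$, $x_1^2+x_3^2$ and $x_1^2+x_2^2$.
Following Matherne--Muller \cite{MM}, put
$$
\ell=\frac{x_1^2+x_2^2+x_3^2}{x_2x_3},\qquad\varphi=\frac{x_0\ell^2+(x_0-1)^2}{x_1}.
$$
The element $\ell$, and hence $\varphi$, is Laurent in the seeds mutated at $2$ and at $3$.
The coefficient of $x_1^{-1}$ in $\varphi$ is $(x_0x_3^2+x_2^2)(x_0x_2^2+x_3^2)/(x_2x_3)^2$, so $\varphi$ is also Laurent in the seed mutated at $1$.
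Thus $\varphi\in\cA^\up$.

In the reduced quotient, $\psi(\ell)=(\zeta_1^2+\zeta_2^2+\zeta_3^2)/(\zeta_2\zeta_3)$, and $\psi(x_0)=-1$ at $t=-\xi$.
So $\psi(\varphi)$ has a pole at $t=-\xi$ with residue $(4-\psi(\ell)^2)/\zeta_1\ne0$.
Hence $\psi(\varphi)\notin R[t]_\bfF$.

\end{document}
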